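\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem*{starthm}{Theorem $\star$}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hgt}{ht}

\title{Host's equidistribution theorem at the Poisson scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be an ergodic $\times p$ invariant measure of positive entropy, and let $m$ be independent of $p$. We prove that the first $N$ points of the $\times m$ orbit of a $\mu$ typical point, viewed at scale $1/N$, converge to a Poisson process. Thus $\mu$ typical points are Poisson generic in base $m$, and their orbits have exponentially distributed gaps. No mixing or Fourier decay is assumed. The Poisson limit holds also for diagonal endomorphisms of $\T^d$. When $p$ divides no power of $m$, we show in addition that shrinking targets are hit with the same critical exponent as for Lebesgue measure. This carries the theorems of Host, Lindenstrauss and Hochman--Shmerkin down to the smallest possible scale, under their original hypotheses.
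\end{abstract}

\section{Introduction}
For an integer $p\geq 2$ let $T_p$ be multiplication by $p$ on $\T=\R/\Z$, and let $\lambda$ be the Lebesgue measure. Integers $m,p\geq2$ are called independent, written $m\not\sim p$, when $\log m/\log p$ is irrational. We ask how far down in scale the following Theorem remains true.

\begin{starthm}
Suppose that $\mu$ is invariant, ergodic and of positive entropy for $T_p$, and that $m\not\sim p$. Then the $T_m$ orbit of $\mu$ almost every point equidistributes for $\lambda$.
\end{starthm}

The first cases, for certain measures with independent digits, are due to Cassels \cite{Cassels} and Schmidt \cite{Schmidt}. Host \cite{Host95} discovered that for coprime $m,p$ positive entropy alone suffices, and so obtained a pointwise form of Rudolph's $\times2,\times3$ Theorem \cite{Rudolph}. The arithmetic condition was weakened by Lindenstrauss \cite{Lind} and brought to its final form by Hochman and Shmerkin \cite{HS}. Hochman \cite{HochShort} later found a short proof.

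Theorem $\star$ tests the orbit against a fixed interval. However, $N$ points can be evenly spread down to scale $1/N$, and at that scale a random sample looks like a Poisson process. The closest earlier work, on small scales and on higher dimensions, is the following.
\begin{enumerate}
\item For $\lambda$ typical $x$, Rudnick and Zaharescu \cite{RZ} showed that $m^nx$ has Poissonian spacings. Peres and Weiss proved a digital version, called Poisson genericity (see \cite{ABM}), which was extended in \cite{ABC} to exponentially mixing measures in their own base. For the sequence $x^n$, with $x$ typical for a self similar measure, see \cite{ACWW}. Questions on rates and finer statistics in an independent base are raised, for self similar measures, in \cite{AlgSurvey}.

\item Chow and Yu \cite{CY} recently proved Velani's Conjecture, the shrinking target law for $T_2$ and the middle-third Cantor measure, after progress in \cite{ACY,DLWW,Bandi}. For general measures of positive entropy, an effective form of Rudolph's Theorem is given in \cite{BLMV}.

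\item On $\T^d$, equidistribution theorems were proved by Meiri and Peres \cite{MP} and Host \cite{Host00} under coprimality assumptions, and by Hochman under irreducibility assumptions (see the account in \cite{HochDense}). Algom \cite{AlgSim,AlgDiag} treated the $T_m\times T_n$ orbits of points typical for a $T_p\times T_p$ invariant measure, provided some non-principal projection lowers its dimension. Such a projection need not exist \cite{AlgProj}.
\end{enumerate}

Our main result is that positive entropy by itself forces Poisson statistics. Call a sequence $(\rho_N)$ of probability measures on $\T^d$ \emph{spread out} if $\rho_N$ gives mass $O(1/N)$ to every cube of side $N^{-1/d}$. The basic example is the Lebesgue measure. Given a sequence $(y_n)$ in $\T^d$, draw $z$ according to $\rho_N$ and form the point process
$$\Pi_N=\sum_{n\geq1}\delta_{(n/N,\ N^{1/d}(y_n-z))}\qquad\text{on }[0,\infty)\times\R^d,$$
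where $y_n-z$ is represented in $[-\frac12,\frac12)^d$. The only randomness in $\Pi_N$ is the choice of $z$.

\begin{theorem}\label{Theorem Poisson}
Let $p_j,m_j\geq2$, $1\leq j\leq d$, be integers such that the numbers $\alpha_j=\log m_j/\log p_j$ are irrational and distinct. Let $\mu$ be an ergodic $T_{p_1}\times\dots\times T_{p_d}$ invariant probability measure, each of whose $d$ marginals has positive entropy. Let $(\rho_N)$ be spread out.

Then for $\mu$ almost every $x$, the processes $\Pi_N$ of the orbit $y_n=(T_{m_1}\times\dots\times T_{m_d})^nx$ converge in distribution to the Poisson process of intensity one on $[0,\infty)\times\R^d$.
\end{theorem}

For $d=1$ the hypotheses are exactly those of Theorem $\star$, and we obtain the following. For a word $w$, let $c_N(w)$ be the number of positions $n\leq N$ at which $w$ begins in the base $m$ expansion of $x$.

\begin{Corollary}\label{Corollary circle}
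Let $\mu$ and $m$ be as in Theorem $\star$. Then $\mu$ almost every $x$ has these properties:
\begin{enumerate}
\item It is Poisson generic in base $m$: for all $t>0$ and $i\geq0$, the proportion of words $w$ of length $k$ with $c_{tm^k}(w)=i$ tends to $e^{-t}t^i/i!$ as $k\to\infty$.
\item For all $t>0$, the proportion of the $N$ gaps between the points $T_mx,\dots,T_m^Nx$ that are longer than $t/N$ tends to $e^{-t}$.
\item If $k=k(N)$ satisfies $m^k=o(N)$, then $\sum_{|w|=k}\big|c_N(w)/N-m^{-k}\big|\to0$.
\end{enumerate}
\end{Corollary}

Theorem $\star$ is part (3) for constant $k$, and by part (1) the range of $k$ cannot be enlarged. Replacing positive entropy by the absence of atoms would prove Furstenberg's $\times2,\times3$ Conjecture. For $d\geq2$, measures on the diagonal show that the distinctness of the $\alpha_j$ cannot simply be dropped. The projection hypothesis of \cite{AlgDiag} forces both marginals to have positive entropy, so Theorem \ref{Theorem Poisson} applies to all the measures and maps of (\cite{AlgDiag}, Theorem 1.1 part (2)).

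Theorem \ref{Theorem Poisson} describes the orbit near most points $z$. Under the arithmetic condition of \cite{Lind} we can also treat prescribed targets. Let $\|\cdot\|$ denote the distance to $\Z$.

\begin{theorem}\label{Theorem targets}
Let $\mu$ be as in Theorem $\star$, and let $m\geq2$ be such that $p$ divides no power of $m$. Fix $\tau>0$ and a sequence $(z_n)$ in $\T$, and consider the inequality
$$\|m^nx-z_n\|<n^{-\tau}.$$
Then for $\mu$ almost every $x$:
\begin{enumerate}
\item If $\tau>1$, it has finitely many solutions $n$.
\item If $\tau<1$, the number of solutions $n\leq N$ is asymptotic to $\sum_{n\leq N}2n^{-\tau}$.
\end{enumerate}
\end{theorem}

So the threshold in Velani's Conjecture is the same for every ergodic $T_3$ invariant measure of positive entropy. Unlike \cite{CY}, we do not decide the critical case $\tau=1$. We also make no claim about a rate in Theorem \ref{Theorem Poisson}, or about convergence of the higher moments of $\Pi_N$.

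We close the introduction with a description of the method. Nothing is assumed about $\widehat\mu$, and we never estimate it. Instead we look at $O(\log N)$ consecutive digits and cut them into $R$ blocks. By the Shannon--McMillan--Breiman Theorem, their law is dominated, at a cost $N^{o(1)}$, by a measure $\nu$ under which the blocks are independent. Any estimate for $\nu$ that saves a power of $N$, however small, therefore passes to $\mu$.

The key estimate, Proposition \ref{Prop key}, says that under $\nu$ most pairs of orbit points are independent and uniform at any prescribed polynomial scale. It has two ingredients. The first is that high convolution powers of a single block are nearly flat. This is a variant of the entropy growth theorem of Lindenstrauss, Meiri and Peres \cite{LMP} (see also \cite{Khalil}), and our proof borrows the use of the Berry--Esseen Theorem from Hochman \cite{HochInv}. The second is that few powers of $m$ lie near a generalized arithmetic progression of polynomial size. This is an approximate sum-product statement, and the idea of specializing to algebraic numbers comes from Chang \cite{Chang}. The two are combined by H\"older's inequality across the blocks, in the manner of work on integers with missing digits such as \cite{Maynard}.

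For Theorem \ref{Theorem targets} we apply the key estimate to the first digits of $x$, conditioning on the later ones as in \cite{Host95,Lind}. For Theorem \ref{Theorem Poisson} we apply it to the digits near position $n\log m/\log p$, and use stationarity and martingale differences as in \cite{HS,HochShort}. This shows that the orbit cannot be predicted at polynomial scales from $O(\log N)$ steps back. A replacement argument of Lindeberg type then gives the Poisson limit.

\medskip
\textbf{Organization} Section \ref{Section pre} sets up the digit process and lists the classical results we use. Section \ref{Section key} proves the key estimate. Theorem \ref{Theorem targets} is proved in Section \ref{Section targets}, and Theorem \ref{Theorem Poisson} and its Corollary in Section \ref{Section Poisson}.

\section{Preliminaries}\label{Section pre}
Implied constants may depend on all fixed parameters, but never on $N$ or $L$. For a finitely supported measure $\kappa$ on $\Z$ we put $\widehat\kappa(\theta)=\sum_w\kappa(w)e^{2\pi iw\theta}$.

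\subsection{The digit process}
Let $\mu$ be as in Theorem \ref{Theorem Poisson}. For $x\in[0,1)^d$ let $\omega_k$ be the vector whose $j$-th entry is the $k$-th digit of $x_j$ in base $p_j$. Under $\mu$ this is an ergodic stationary process. We extend it to a two sided process $(\omega_k)_{k\in\Z}$, with law $\PP$ and shift $\sigma$. Let $\cF_k$ be the $\sigma$-algebra generated by $(\omega_i)_{i\leq k}$, and $\cG_k$ the one generated by $(\omega_i)_{i>k}$.

Until Section \ref{Section replacement} we fix one coordinate and omit the index $j$. Thus $x=\sum_{k\geq1}a_kp^{-k}$, where $(a_k)$ is a coordinate of $(\omega_k)$ with entropy $h>0$, and $\alpha=\log m/\log p$. We identify a word of length $L$ with the integer in $[0,p^L)$ that it represents. Let $X_L=a_1\dots a_L$, and let $\mu_L$ be its law. Then
\begin{equation}\label{Eq split}
p^Lx=X_L+x\circ\sigma^L.
\end{equation}
For a finite valued random variable $W$, we write $\PP(W)$ and $\PP(W\mid\cH)$ for the probability and the conditional probability of the value that $W$ takes. The next Claim is Breiman's argument, for a moving window.

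\begin{Claim}\label{Claim Breiman}
If $f_k\to f$ almost surely and $\sup_k|f_k|\in L^1$, then for every integer $i\geq0$,
$$\frac1L\sum_{0\leq k<L}f_k\circ\sigma^{iL+k}\to\EE f\quad\text{almost surely.}$$
\end{Claim}
\begin{proof}
With $f$ in place of $f_k$ this follows from the ergodic Theorem. Let $r_l=\sup_{k\geq l}|f_k-f|$. The replacement costs at most $\frac1L\sum_{k<l}r_0\circ\sigma^{iL+k}+\frac1L\sum_{k<L}r_l\circ\sigma^{iL+k}$, which tends to $\EE r_l$. Now let $l\to\infty$.
\end{proof}

\begin{Claim}\label{Claim domination}
Fix an integer $R\geq1$ and $\delta>0$. Let $w_1,\dots,w_R$ be the consecutive blocks of length $L$ of $X_{RL}$, and let $\cH$ be $\cF_0$ or $\cG_{RL}$. Almost surely, for all large $L$,
$$\PP(X_{RL}\mid\cH)\leq e^{\delta L}\mu_L(w_1)\cdots\mu_L(w_R).$$
\end{Claim}
\begin{proof}
The functions $f_k=-\log\PP(a_1\mid a_{1-k},\dots,a_0)$ converge almost surely to a function of mean $h$, and have an integrable supremum \cite{Chung}. So Claim \ref{Claim Breiman} gives $\mu_L(w_i)=e^{-hL+o(L)}$.

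Let $X=X_{RL}$ and $W=\omega_1\dots\omega_{RL}$, and let $h'$ be the entropy of $(\omega_k)$. The chain rule and the ergodic Theorem give $\PP(W\mid\cH)=e^{-h'RL+o(L)}$. The Shannon--McMillan--Breiman Theorem gives $\PP(W)=e^{-h'RL+o(L)}$ and $\PP(X)=e^{-hRL+o(L)}$. The ratio $\PP(W\mid X)/\PP(W\mid X,\cH)$ has mean at most $1$, so by Borel--Cantelli it is eventually at most $L^2$. Hence
\[\PP(X\mid\cH)=\frac{\PP(W\mid\cH)}{\PP(W\mid X,\cH)}\leq L^2\,\frac{\PP(W\mid\cH)\,\PP(X)}{\PP(W)}=e^{-hRL+o(L)}.\qedhere\]
\end{proof}

\subsection{Powers of $m$, and heights}
We work in two settings in parallel.
\begin{itemize}
\item \emph{The real setting}: $m\not\sim p$, $\mathbb K=\R$, and $t_n=m^np^{-\lfloor\alpha n\rfloor}\in[1,p)$.
\item \emph{The $q$-adic setting}: $q$ is a prime that divides $p$ but not $m$, $\mathbb K=\mathbb Q_q$, and $t_n=m^n$.
\end{itemize}
In both there is a constant $C$ such that
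\begin{equation}\label{Eq separation}
|t_n-t_{n'}|_{\mathbb K}\geq N^{-C}\qquad\text{for }1\leq n<n'\leq N.
\end{equation}
In the real setting this follows from the bound $\|b\alpha\|\geq(2b)^{-C}$, $b\geq1$, for linear forms in logarithms (\cite{Baker}, Theorem 3.1). In the $q$-adic setting it follows from the elementary bound $|m^b-1|_q\geq 1/(Cb)$. Also, for positive integers $c_i$,
\begin{equation}\label{Eq multiplicative}
\sum c_in_i=\sum c_in_i'\quad\Longrightarrow\quad\prod t_{n_i}^{c_i}=p^{e}\prod t_{n_i'}^{c_i}\ \text{ for an integer }|e|\leq\sum c_i.
\end{equation}

Let $\hgt$ be the absolute logarithmic Weil height (\cite{BG}, Chapter 1). It satisfies $\hgt(ab)\leq\hgt a+\hgt b$, $\hgt(a^k)=|k|\hgt a$ and $\hgt(a+b)\leq\hgt a+\hgt b+\log2$. A root of a monic polynomial has height at most $\log2$ plus the sum of the heights of the coefficients. There are at most $e^{C_D(T+1)}$ algebraic numbers of degree at most $D$ and height at most $T$.

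\subsection{Some classical inequalities}
If $\zeta_1,\dots,\zeta_n$ are martingale differences bounded by $1$, the Azuma--Hoeffding inequality gives $\PP(|\sum\zeta_i|\geq t)\leq2e^{-t^2/2n}$. If they are also independent, with total variance $V$, the Berry--Esseen Theorem shows that $\sum\zeta_i$ lies in any given unit interval with probability at most $C/\sqrt V$, where $C$ is absolute.

For an arc $I\subset\T$ and an integer $H\geq1$, the Selberg polynomials (\cite{Mont}, Chapter 1) are real trigonometric polynomials of degree at most $H$ with
$$S^-\leq1_I\leq S^+,\qquad\int S^\pm\,d\lambda=\lambda(I)\pm\frac1{H+1}.$$
It follows that their coefficients are at most $\lambda(I)+1/H$ in modulus, that $S^+-S^-\leq4$, and that $|S^\pm|\leq\min(5,\,2S^+-S^-)$.

\section{On pairs of orbit points}\label{Section key}

\begin{Proposition}\label{Prop key}
Fix one of the two settings, an integer $K\geq1$ and $0<\varepsilon<1$. There are $0<c\leq\frac12$ and integers $A>K$, $R\geq2$ with the following property. Put
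$$L=A\lceil\log_pN\rceil,\qquad Q=p^L,\qquad\theta_n=\begin{cases}t_n/Q&\text{in the real setting,}\\ m^n/Q^R&\text{in the $q$-adic setting.}\end{cases}$$
For all large $N$ there are a measure $\nu=\nu_N$ of mass at most $1$ on words of length $RL$, and sets $E_0,E_1,\dots,E_N$ of at most $N^\varepsilon$ integers each, such that:
\begin{enumerate}
\item Let $\delta>0$ and let $\cH$ be $\cF_0$ or $\cG_{RL}$. Almost surely, the event
$$\Omega_N=\{\PP(X_{RL}\mid\cH)\leq N^\delta\nu(X_{RL})\}$$
occurs for all large $N$.
\item If $1\leq n,n'\leq N$, $n\notin E_0$ and $n'\notin E_n$, then
$$\sum_{\substack{|u|,|u'|\leq N^K\\(u,u')\neq(0,0)}}|\widehat\nu(u\theta_n+u'\theta_{n'})|\leq N^{-c}.$$
\end{enumerate}
\end{Proposition}

We will use $\Omega_N$ as follows. If $\Psi\geq0$ is a random function on words that is $\cH$ measurable, then
\begin{equation}\label{Eq transfer}
\EE\big(1_{\Omega_N}\Psi(X_{RL})\mid\cH\big)\leq N^\delta\int\Psi\,d\nu.
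\end{equation}

The Proposition rests on two Claims. Let $\mathcal J_L$ be the partition of $\T$ into $2p^L$ equal half open arcs.

\begin{Claim}\label{Claim flat}
For every $\eta>0$ there are an integer $s\geq1$ and sets $W_L$ of words of length $L$ such that:
\begin{enumerate}
\item For every $i\geq0$, almost surely $a_{iL+1}\dots a_{iL+L}\in W_L$ for all large $L$.
\item For all large $L$, every measure $0\leq\kappa\leq\mu_L|_{W_L}$ satisfies $\sum_{J\in\mathcal J_L}\sup_J|\widehat\kappa|^{2s}\leq p^{\eta L}$.
\end{enumerate}
\end{Claim}

For $z_1,z_2,z_3\in\mathbb K$ and $D,B>0$, let $E(z_1,z_2,z_3;D,B)$ be the set of $1\leq n\leq N$ such that
\begin{equation}\label{Eq witness}
|ut_n-b_1z_1-b_2z_2-b_3z_3|_{\mathbb K}\leq N^{-B}\quad\text{for some integers }u\neq0,\ b_1,b_2,b_3\text{ in }[-N^D,N^D].
\end{equation}

\begin{Claim}\label{Claim Dioph}
For all $D,\varepsilon>0$ there is $B$ such that, for all large $N$, we have $|E(z_1,z_2,z_3;D,B)|\leq N^\varepsilon$ whenever $\max|z_i|_{\mathbb K}\leq p$.
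\end{Claim}

\subsection{Proof of Proposition \ref{Prop key} assuming Claims \ref{Claim flat} and \ref{Claim Dioph}}

\textbf{Parameters} These are chosen in the following order, and do not depend on $N$.
\begin{itemize}
\item Let $B_0$ be given by Claim \ref{Claim Dioph} for $K+1$ and $\varepsilon/4$. Fix an integer $A\geq\max(8K+1,B_0\log_2p)$.
\item Apply Claim \ref{Claim flat} with $\eta_1=\varepsilon/(16A)$, obtaining $s_1$ and $W_L^1$. Put $c=A\eta_1/(4s_1)$.
\item Apply Claim \ref{Claim flat} with $\eta_2=c/(8A)$, obtaining $s$ and $W_L^2$.
\item Put $e_0=2$. For $j=1,\dots,2s$ let $D_j=3K+2+2Ae_{j-1}$, and let $B_j$ be given by Claim \ref{Claim Dioph} for $D_j$ and $\varepsilon/4$. Choose an integer $g_j\geq\max(1,B_j\log_2p)$ and put $e_j=e_{j-1}+g_j+1$. Finally, let $R=e_{2s}$.
\end{itemize}
Write $H=N^K$. For large $N$ we have $N^A\leq Q\leq N^{2A}$, $2^{-L}\leq N^{-B_0}$ and $2^{-Lg_j}\leq N^{-B_j}$.

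Let $\kappa$ be the restriction of $\mu_L$ to $W_L^1\cap W_L^2$, and define $\nu(w_1\dots w_R)=\kappa(w_1)\cdots\kappa(w_R)$. Since $L=O(\log N)$, part (1) follows from Claim \ref{Claim domination} and Claim \ref{Claim flat} part (1).

For part (2) let $\varphi=|\widehat\kappa|\leq1$. For $\bu=(u,u')\in\Z^2$ put $|\bu|=\max(|u|,|u'|)$ and
$$\xi(\bu)=ut_n+u't_{n'},\qquad\psi_i(\bu)=Q^i(u\theta_n+u'\theta_{n'})\bmod1.$$
Thus $\psi_i=Q^{i-1}\xi$ in the real setting, $\psi_i=\xi/Q^{R-i}$ in the $q$-adic setting, and
\begin{equation}\label{Eq product}
|\widehat\nu(u\theta_n+u'\theta_{n'})|=\prod_{i=0}^{R-1}\varphi(\psi_i(\bu)).
\end{equation}
One factor of this product will save a power of $N$. The others will pay for the sum over $\bu$.

\medskip
\textbf{The exceptional sets} Call $J\in\mathcal J_L$ \emph{heavy} if $\sup_J\varphi>Q^{-\eta_1/(2s_1)}$. By Claim \ref{Claim flat} there are at most $Q^{2\eta_1}\leq N^{\varepsilon/4}$ heavy arcs, and outside them $\varphi\leq N^{-2c}$. In the real setting let $z_J\in[0,1)$ be the left endpoint of $J$. In the $q$-adic setting let $z_J$ be the unique integer in $[0,Q)$ with $z_J/Q\in J$, or $0$ if there is none.

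Consider the following triples $(z,D,B)$: the triples $(z_J,K+1,B_0)$ for heavy $J$, and the triples $(0,D_j,B_j)$ for $1\leq j\leq2s$. Taking unions over this list, define
$$E_0=\bigcup E(1,z,0;D,B),\qquad E_n=\bigcup E(1,z,t_n;D,B).$$
Each of these sets has at most $(N^{\varepsilon/4}+2s)N^{\varepsilon/4}\leq N^\varepsilon$ elements. Fix $n\notin E_0$ and $n'\notin E_n$. Then for every triple on the list,
\begin{equation}\label{Eq no relation}
|\xi(\bu)-z-b|_{\mathbb K}>N^{-B}\qquad\text{whenever }0<|\bu|\leq N^D,\ b\in\Z,\ |b|\leq N^D.
\end{equation}
Here we use $n'\notin E_n$ if $u'\neq0$, and $n\notin E_0$ if $u'=0$.

\medskip
\textbf{One small factor} Let $i_0=1$ in the real setting and $i_0=R-1$ in the $q$-adic setting. Suppose $0<|\bu|\leq H$ and $\psi_{i_0}(\bu)$ lies in a heavy arc $J$. In the real setting $|\xi(\bu)-z_J-b|\leq1/Q$ for an integer $b=O(H)$. In the $q$-adic setting $\xi(\bu)\equiv z_J\bmod Q$. Both contradict \eqref{Eq no relation}. Therefore
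\begin{equation}\label{Eq one factor}
\varphi(\psi_{i_0}(\bu))\leq N^{-2c}\qquad\text{for }0<|\bu|\leq H.
\end{equation}

\medskip
\textbf{Four factors that separate the frequencies} Fix $1\leq j\leq2s$ and write $g=g_j$. Let $l=e_{j-1}$ in the real setting and $l=R-e_j+1$ in the $q$-adic setting. As $j$ varies, the ranges $[l,l+g]\subset[0,R-1]$ are disjoint and avoid $i_0$. We have
\begin{equation}\label{Eq range}
\|\psi_l(\bu)\|>Q^{-g}\qquad\text{for }0<|\bu|\leq16H^3.
\end{equation}
Indeed, suppose this fails. In the real setting $\xi(Q^{e_{j-1}-1}\bu)$ is then within $Q^{-g}$ of an integer. In the $q$-adic setting $\xi(\bu)\equiv b\bmod Q^{e_j-1}$ for an integer $|b|\leq Q^{e_{j-1}}$. All the coefficients involved are at most $N^{D_j}$, so both contradict \eqref{Eq no relation}.

Call a point of $\T$ \emph{major} if it equals $r+\beta$, where $r$ is a rational with denominator at most $8H^2$ and $|\beta|\leq Q^{-3/2}$. We claim that
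\begin{equation}\label{Eq minor}
\text{if }0<|\bu|\leq2H,\text{ then }\psi_i(\bu)\text{ is not major for some }l\leq i<l+g.
\end{equation}
Otherwise write $\psi_i(\bu)=r_i+\beta_i$ for all these $i$. Since $\psi_{i+1}=Q\psi_i$, consecutive terms satisfy $\|Qr_i-r_{i+1}\|\leq2Q^{-1/2}<(8H^2)^{-2}$. So $Qr_i\equiv r_{i+1}\bmod1$, and hence $\beta_{i+1}=Q\beta_i$. It follows that $|\beta_l|\leq Q^{-g-1/2}$. Multiplying $\bu$ by the denominator of $r_l$ now contradicts \eqref{Eq range}.

Let $i$ be given by \eqref{Eq minor} for the vector $(1,0)$, and let
$$Z=\{\bu:\ |\bu|\leq2H,\ \|\psi_i(\bu)\|<Q^{-2}\}.$$
If $Z$ contained two linearly independent vectors, eliminating the second coordinate would give an integer $0<k\leq8H^2$ with $\|k\psi_i(1,0)\|\leq4HQ^{-2}$, making $\psi_i(1,0)$ major. So $Z$ consists of multiples $k\bu_0$, $|k|\leq2H$, of one primitive vector with $|\bu_0|\leq2H$. Let $i'$ be given by \eqref{Eq minor} for $\bu_0$. Then $\|\psi_{i'}(\bu)\|\geq Q^{-2}$ for every non-zero $\bu\in Z$.

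Put $I_j=\{i,i+1,i',i'+1\}\subset[l,l+g]$. If $\|y\|\geq Q^{-2}$, then $\|y\|$ or $\|Qy\|$ is at least $1/(2Q)$. So every $\bu$ with $0<|\bu|\leq2H$ has $\|\psi_k(\bu)\|\geq1/(2Q)$ for some $k\in I_j$. Applying this to differences, we see that a vector with $|\bu|\leq H$ is determined by the arcs of $\mathcal J_L$ that contain $\psi_k(\bu)$, $k\in I_j$. Therefore
\begin{equation}\label{Eq sieve}
\sum_{|\bu|\leq H}\prod_{k\in I_j}\varphi(\psi_k(\bu))^{2s}\leq\Big(\sum_{J\in\mathcal J_L}\sup_J\varphi^{2s}\Big)^{|I_j|}\leq Q^{4\eta_2}\leq N^c.
\end{equation}

\textbf{Conclusion} The sets $\{i_0\},I_1,\dots,I_{2s}$ are disjoint. By \eqref{Eq product}, \eqref{Eq one factor}, H\"older's inequality and \eqref{Eq sieve}, the sum in part (2) is at most
$$N^{-2c}\prod_{j=1}^{2s}\Big(\sum_{|\bu|\leq H}\prod_{k\in I_j}\varphi(\psi_k(\bu))^{2s}\Big)^{1/(2s)}\leq N^{-c}.$$
This proves the Proposition. \qed

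\subsection{Proof of Claim \ref{Claim flat}}
It suffices to prove the Claim with $4\eta$ in place of $\eta$ in part (2).

Let $v_k=\Var(x\mid a_{1-k},\dots,a_0)$. By martingale convergence, $v_k\to v_\infty=\Var(x\mid(a_i)_{i\leq0})$ almost surely. Since $x\circ\sigma=px-a_1$, the event $\{v_\infty=0\}$ is almost surely contained in its preimage under $\sigma$, so it has probability $0$ or $1$. In the second case $a_1$ would be determined by the past, contradicting $h>0$. We may therefore fix $v>0$ with $\PP(v_\infty<v)<\eta$ and $\PP(v_\infty=v)=0$.

Say that a word $w$ of positive probability is \emph{active at $k$} if the variance of $x$, given that $X_k$ equals the first $k$ letters of $w$, is at least $vp^{-2k}$. Let $W_L$ consist of the words of length $L$ that are active at all but at most $\eta L$ values $0\leq k<L$. Part (1) is Claim \ref{Claim Breiman} for $f_k=1_{\{v_k<v\}}$.

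Let $r$ be a large integer with $p^{-2r}\leq v/2$, and put $s=p^{2r}$. Below, $C$ denotes constants that depend only on $p$ and $v$. Take independent copies $x^{(1)},\dots,x^{(2s)}$ of $x$, and signs $\epsilon_i$, exactly $s$ of which are positive. Then
$$\int_{\T}|\widehat\kappa|^{2s}\,d\lambda\leq\PP(\mathcal E),\qquad\text{where }\mathcal E=\Big\{\sum\epsilon_iX_L^{(i)}=0\text{ and all }X_L^{(i)}\in W_L\Big\}.$$
Let $\cH_k$ be generated by the first $k$ digits of all the copies, and define
$$U_k=p^{k-r}\sum_i\epsilon_i\,\EE(x^{(i)}\mid\cH_k),\qquad V_k=\frac1{1+U_k^2}.$$
Call $k$ \emph{rich} if at least $s$ of the copies are active at $k$. This event lies in $\cH_k$. We claim that
\begin{equation}\label{Eq drift}
\EE(V_{k+r}\mid\cH_k)\leq Cr\,p^{-r\cdot1_{\{k\text{ rich}\}}}\,V_k.
\end{equation}

Given $\cH_k$, we have $U_{k+r}=p^rU_k+S$, where $S$ is a sum of $2s$ independent centered variables bounded by $1$. We split according to whether $|S|\geq p^r|U_k|/2$. The Azuma--Hoeffding inequality gives
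\begin{equation}\label{Eq tail}
\EE(V_{k+r}\mid\cH_k)\leq2e^{-U_k^2/16}+\frac1{1+p^{2r}U_k^2/4}.
\end{equation}
The right side is always at most $CV_k$, and it is at most $Cp^{-r}V_k$ when $U_k^2>32r\log p$. It remains to treat a rich $k$ with $U_k^2\leq32r\log p$. Each active copy contributes at least $v-p^{-2r}\geq v/2$ to the variance of $S$. By Berry--Esseen, $U_{k+r}$ lies in each unit interval with probability at most $Cp^{-r}$. Summing over unit intervals gives $\EE(V_{k+r}\mid\cH_k)\leq Cp^{-r}$, and $V_k\geq1/(Cr)$ in this case. This proves \eqref{Eq drift}.

Now fix $r$ so large that the constant in \eqref{Eq drift} satisfies $1\leq Cr\leq p^{\eta r}$. Let $M=\lfloor L/r\rfloor-1$. For $0\leq b<r$, let $Y_b$ be the number of rich values among $b,b+r,\dots,b+(M-1)r$. Iterating \eqref{Eq drift},
$$\EE\big(p^{rY_b}\,V_{b+Mr}\big)\leq(Cr)^M\leq p^{\eta L}.$$
On $\mathcal E$ at most $2\eta L$ values $k<L$ are not rich, so $rY_b\geq L-2r-2\eta L$ for some $b$. Also on $\mathcal E$ we have $|\sum\epsilon_ix^{(i)}|\leq sp^{-L}$. Since $|\EE(x^{(i)}\mid\cH_k)-x^{(i)}|\leq p^{-k}$, it follows that $V_k\geq1/(1+9s)$ for all $k\leq L$. Markov's inequality now gives $\PP(\mathcal E)=O(p^{-(1-3\eta)L})$.

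Finally, $f=\widehat\kappa^{\,s}$ is a trigonometric polynomial of degree at most $sp^L$, so $\|f'\|_2\leq2\pi sp^L\|f\|_2$. Hence
$$\sum_{J\in\mathcal J_L}\sup_J|f|^2\leq2p^L\int|f|^2\,d\lambda+2\int|ff'|\,d\lambda=O\big(p^L\,\PP(\mathcal E)\big)=O(p^{3\eta L}),$$
which is at most $p^{4\eta L}$ for large $L$. \qed

\subsection{Proof of Claim \ref{Claim Dioph}}
Suppose the Claim fails. Then along an infinite set of $N$ there are $B(N)\to\infty$ and $z_i=z_i(N)$ such that $E=E(z_1,z_2,z_3;D,B(N))$ has more than $N^\varepsilon$ elements. Fix a non-principal ultrafilter on this set of $N$. In this proof, ``almost all $N$'' refers to it, and we identify sequences that agree for almost all $N$. We first turn the approximate relations \eqref{Eq witness} into exact relations between algebraic numbers, and then count.

\medskip
\textbf{Specialization} Let $\mathbb F$ be the ring of sequences in $\mathbb K$ of size $N^{O(1)}$, modulo the ideal of sequences that, for every $C$, have size at most $N^{-C}$ for almost all $N$. This is a field. Let $\mathbb A$ be the set of sequences of algebraic numbers of bounded degree and of height $O(\log N)$. By the properties of heights, $\mathbb A$ is an algebraically closed field. Its rational sequences form a subfield $\mathbb A_0$, which also embeds in $\mathbb F$.

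The algebra $\mathcal R=\mathbb A_0[z_1,z_2,z_3]\subset\mathbb F$ is a finitely generated domain. By the Nullstellensatz, each non-zero element of $\mathcal R$ has a non-zero image under some $\mathbb A_0$-algebra homomorphism $\mathcal R\to\mathbb A$. So there are three such homomorphisms $\phi_1,\phi_2,\phi_3$ that are jointly injective on the $\mathbb A_0$-span of $z_1,z_2,z_3$. Represent $\phi_l(z_i)$ by a sequence $\zeta_{l,i}(N)$. For each $n\in E$ fix integers as in \eqref{Eq witness}, and put
$$\gamma_l(n)=u^{-1}\big(b_1\zeta_{l,1}+b_2\zeta_{l,2}+b_3\zeta_{l,3}\big).$$
There is a constant $D_0$ such that, for each $N$, these numbers lie in one number field of degree at most $D_0$ and have height at most $D_0\log N$.

For any sequence $n=n(N)\in E$, \eqref{Eq witness} says that $t_n=u^{-1}\sum b_iz_i$ in $\mathbb F$. So $\phi_l(t_n)=\gamma_l(n)$ in $\mathbb A$. Fix an integer $s>2/\varepsilon$, and a large integer $k\geq2$ depending only on $D_0$ and $\varepsilon$. For almost all $N$:
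\begin{enumerate}
\item[(a)] The map $\gamma=(\gamma_1,\gamma_2,\gamma_3)$ is injective on $E$.
\item[(b)] If $i\leq s$ and $n_j,n_j'\in E$ satisfy $\sum_{j=1}^ik^jn_j=\sum_{j=1}^ik^jn_j'$, then there is an integer $|e|\leq2k^i$ with $\prod_j\gamma_l(n_j)^{k^j}=p^e\prod_j\gamma_l(n_j')^{k^j}$ for $l=1,2,3$.
\end{enumerate}
Indeed, otherwise we could choose a counterexample for almost every $N$. For (a), joint injectivity would give $t_n=t_{n'}$ in $\mathbb F$, contradicting \eqref{Eq separation}. For (b), the index $i$ and the exponent $e$ in \eqref{Eq multiplicative} take finitely many values, so they are constant for almost all $N$. Then \eqref{Eq multiplicative} is an identity in $\mathcal R$, and applying the $\phi_l$ gives a contradiction.

\medskip
\textbf{Counting} Fix a large $N$ for which (a) and (b) hold. Choose $E'\subset E$ with $|E'|\geq|E|/8$ on which each $\gamma_l$ vanishes either everywhere or nowhere, and discard the vanishing coordinates. Consider the map
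$$(E')^s\to\Z,\qquad(n_1,\dots,n_s)\mapsto\sum k^jn_j,$$
which takes at most $sk^sN$ values. Suppose two tuples in one fiber agree in all coordinates $j>i$. Taking heights in (b) and dividing by $k^i$,
$$\hgt\big(\gamma_l(n_i)/\gamma_l(n_i')\big)\leq\frac{4D_0}{k}\log N+2\log p.$$
For $k$ large in terms of $D_0$ and $\varepsilon$, and $N$ large, at most $N^{\varepsilon/6}$ algebraic numbers of degree at most $D_0$ satisfy this bound. By (a), once the coordinates $j>i$ of a tuple in the fiber are given, there are at most $N^{\varepsilon/2}$ choices for $n_i$. So each fiber has at most $N^{s\varepsilon/2}$ elements, and
$$(N^\varepsilon/8)^s\leq sk^sN^{1+s\varepsilon/2}.$$
Since $s\varepsilon/2>1$, this is false for large $N$. \qed

\section{On the proof of Theorem \ref{Theorem targets}}\label{Section targets}
Since $p$ divides no power of $m$, we may work in the $q$-adic setting. Here $N$ runs over the large powers of $2$, and $N/2<n\leq N$. Let $I_n$ be the target arc, of length $2n^{-\tau}$. Fix an integer $K\geq\tau+1$, and let $S_n^\pm$ be the Selberg polynomials of $I_n$ of degree $N^K$. Their coefficients are $O(N^{-\tau})$.

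We apply Proposition \ref{Prop key} with $\cH=\cG_{RL}$, choosing $\varepsilon$ and $\delta$ below. By \eqref{Eq split}, $m^nx=\theta_nX_{RL}+\beta_n$ with $\beta_n$ measurable for $\cH$. For $n\notin E_0$, the terms with $u'=0$ in part (2) give $\sum_{0<|u|\leq N^K}|\widehat\nu(u\theta_n)|\leq1$. Since $|S_n^\pm|\leq2S_n^+-S_n^-$, we obtain
\begin{equation}\label{Eq first moment}
\int|S_n^\pm(\theta_nw+\beta_n)|\,d\nu(w)=O(N^{-\tau})\qquad\text{for }n\notin E_0,
\end{equation}
uniformly in $\beta_n$.

\medskip
\textbf{Proof of part (1)} We first need a weak bound that holds also for $n\in E_0$. Let $L'=\lfloor\log_pN\rfloor$, so that $\lambda(I_n)<p^{-L'}$. By \eqref{Eq split}, given $\cG_{L'}$, the event $m^nx\in I_n$ determines $m^nX_{L'}$ modulo $p^{L'}$, and hence $X_{L'}$ modulo $q^{L'}$. Apply Claim \ref{Claim flat} with $p^\eta=q^{1/2}$ and $\kappa=\mu_{L'}|_{W_{L'}}$. The points $b/q^{L'}$ lie in distinct arcs of $\mathcal J_{L'}$. So, by H\"older's inequality, each residue class modulo $q^{L'}$ has $\kappa$ mass at most
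$$q^{-L'}\sum_{0\leq b<q^{L'}}|\widehat\kappa(b/q^{L'})|\leq q^{-L'/(4s)}.$$
Combine this with Claim \ref{Claim domination} for $R=1$. We get $0<\gamma<1$ and events $\Omega_N'$, occurring almost surely for all large $N$, such that $\PP(\Omega_N'\cap\{m^nx\in I_n\})\leq N^{-\gamma}$ for all $N/2<n\leq N$.

Take $\varepsilon=\gamma/2$ and $\delta=(\tau-1)/2$. Use the weak bound for $n\in E_0$, and \eqref{Eq transfer} with \eqref{Eq first moment} for the other $n$. The probability that $\Omega_N\cap\Omega_N'$ occurs and there is a solution in $(N/2,N]$ is at most
$$N^{-\gamma/2}+O(N^{\delta+1-\tau}).$$
This is summable over the powers of $2$, and Borel--Cantelli proves part (1).

\medskip
\textbf{Proof of part (2)} Take $\varepsilon=(1-\tau)/2$. Fix a sign, and let $g_n=S_n^\pm-\int S_n^\pm\,d\lambda$. For $N/2\leq M\leq N$ put
$$Z_M(w)=\sum_{N/2<n\leq M,\ n\notin E_0}g_n(\theta_nw+\beta_n).$$
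Expand $\int Z_M^2\,d\nu$. A pair with $n'\notin E_n$ contributes $O(N^{-2\tau-c})$, by part (2) of Proposition \ref{Prop key}. A pair with $n'\in E_n$ contributes $O(N^{-\tau})$, by \eqref{Eq first moment} and the boundedness of $g_{n'}$. With $c'=\min(c,\varepsilon)$ we get
$$\int Z_M^2\,d\nu=O(N^{2-2\tau-c}+N^{1+\varepsilon-\tau})=O(N^{2-2\tau-c'}).$$
Take $\delta=c'/2$. By \eqref{Eq transfer} and Chebyshev's inequality,
$$\PP\Big(\Omega_N\cap\{|Z_M(X_{RL})|>N^{1-\tau}/\log N\}\Big)=O(N^{-c'/2}\log^2N).$$
Apply this with both signs to $\lceil\log N\rceil+1$ equally spaced values of $M$ from $N/2$ to $N$, and use Borel--Cantelli. Almost surely, for all large $N$ and these $M$,
$$\#\{N/2<n\leq M:\ m^nx\in I_n\}=\sum_{N/2<n\leq M}2n^{-\tau}+O(N^{1-\tau}/\log N),$$
where the error term absorbs the set $E_0$. By monotonicity the same holds for all $N/2\leq M\leq N$. Summing over the powers of $2$ proves part (2). \qed

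\section{On the proof of Theorem \ref{Theorem Poisson}}\label{Section Poisson}

\subsection{The orbit cannot be predicted at polynomial scales}
We still work with one coordinate. Recall that $\cF_k$ records the digits of all the coordinates.

\begin{Proposition}\label{Prop predict}
For every integer $K\geq1$ there is $C$ with the following property. For all $1\leq n\leq N$, let $g_{N,n}:\T\to[-1,1]$ be a random $N^K$-Lipschitz function that is $\cF_{\lfloor\alpha n-C\log N\rfloor}$ measurable. Then almost surely
$$\frac1N\sum_{n=1}^N\Big(g_{N,n}(m^nx)-\int g_{N,n}\,d\lambda\Big)\to0.$$
\end{Proposition}

\begin{proof}
First let $N$ run over the powers of $2$. Apply Proposition \ref{Prop key} in the real setting, with $K+1$ in place of $K$, $\varepsilon=\frac12$, $\cH=\cF_0$ and $\delta=c/4$. Let $\mathcal T$ be the set of real trigonometric polynomials of degree at most $N^{K+1}$, with mean zero and bounded by $1$. It is compact, and invariant under translations and under change of sign. Define
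$$\Delta_{N,n}=\sup_{g\in\mathcal T}\EE\big(g(t_nQ^{R-1}x)\mid\cF_0\big),\qquad\Delta'_{N,n}=\sup_{g\in\mathcal T}\EE\big(1_{\Omega_N}\,g(\theta_nX_{RL})\mid\cF_0\big).$$
Let $k_n=\lfloor\alpha n\rfloor-(R-1)L$. From now on we omit the $O(\log N)$ values of $n$ with $k_n<0$. By \eqref{Eq split}, $m^nx$ is the sum of $t_nQ^{R-1}\,x\circ\sigma^{k_n}$ and an $\cF_{k_n}$ measurable term. Hence
\begin{equation}\label{Eq conditional}
\sup_{g\in\mathcal T}\big|\EE(g(m^nx)\mid\cF_{k_n})\big|=\Delta_{N,n}\circ\sigma^{k_n}.
\end{equation}
We claim that
\begin{equation}\label{Eq Delta}
\frac1N\sum_{n\leq N}\Delta_{N,n}\circ\sigma^{k_n}\to0\quad\text{almost surely.}
\end{equation}

By \eqref{Eq split}, $|t_nQ^{R-1}x-\theta_nX_{RL}|\leq p/Q$. The members of $\mathcal T$ are $2\pi N^{K+1}$-Lipschitz, and $Q\geq N^{K+2}$. So
$$\Delta_{N,n}\leq\Delta'_{N,n}+\PP(\Omega_N^c\mid\cF_0)+O(1/N).$$
To treat the first term, fix the past and choose $g_n\in\mathcal T$ attaining $\Delta'_{N,n}$. By \eqref{Eq transfer}, Cauchy--Schwarz and part (2) of Proposition \ref{Prop key},
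$$\frac1N\sum_n\Delta'_{N,n}\leq N^{c/4}\Big(\int\Big|\frac1N\sum_ng_n(\theta_nw)\Big|^2d\nu(w)\Big)^{1/2}\leq N^{c/4}\big(N^{-c}+2N^{-1/2}\big)^{1/2}\leq2N^{-c/4}.$$
By stationarity, the non-negative variable $\frac1N\sum_n\Delta'_{N,n}\circ\sigma^{k_n}$ has mean at most $2N^{-c/4}$. This is summable over the powers of $2$, so the variable tends to $0$ almost surely.

For the second term let $f_{N_0}=\PP(\bigcup_{N\geq N_0}\Omega_N^c\mid\cF_0)$. The $k_n$ lie in $[0,\alpha N]$ and take each value at most $1+1/\alpha$ times. So the ergodic Theorem gives
$$\limsup_N\frac1N\sum_n\PP(\Omega_N^c\mid\cF_0)\circ\sigma^{k_n}\leq(1+\alpha)\,\EE f_{N_0}.$$
By part (1) of Proposition \ref{Prop key}, $\EE f_{N_0}\to0$ as $N_0\to\infty$. This proves \eqref{Eq Delta}.

For general $N$, use the $k_n$ and $\mathcal T$ of the power of $2$ in $[N,2N)$. Choose $C$ so that $k_n\geq\alpha n-C\log N$. Then $g_{N,n}$ is $\cF_{k_n}$ measurable. Taking a Fej\'er mean shows that $g_{N,n}-\int g_{N,n}\,d\lambda$ is uniformly within $O(\log N/N)$ of twice a member of $\mathcal T$. By \eqref{Eq conditional} and \eqref{Eq Delta}, it remains to show that almost surely
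\begin{equation}\label{Eq martingale}
\frac1N\sum_n\Big(g_{N,n}(m^nx)-\EE\big(g_{N,n}(m^nx)\mid\cF_{k_n}\big)\Big)\to0.
\end{equation}
In the $n$-th term, truncate $x$ after the digit $\lceil\alpha n+(K+1)\log_pN\rceil$. This changes the term by at most $2/N$. For some $G=O(\log N)$, the new terms form a bounded martingale difference sequence along each residue class modulo $G$. By the Azuma--Hoeffding inequality, their average exceeds a fixed $\epsilon>0$ in modulus with probability at most $2G\exp(-c_\epsilon N/G)$. This is summable in $N$, which proves \eqref{Eq martingale}.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem Poisson}}\label{Section replacement}
We return to all $d$ coordinates. Convergence in distribution of point processes is equivalent to convergence of their Laplace functionals at every continuous compactly supported $f\geq0$ (\cite{Kall}, Theorem 16.16). Since $(\rho_N)$ is spread out, the expected number of points of $\Pi_N$ in $[t,t']\times[-\Lambda,\Lambda]^d$ is $O_\Lambda(t'-t+1/N)$, for every $x$. By approximation, it therefore suffices to treat countably many Lipschitz functions $f$ that vanish for small times.

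Fix one such $f$, supported in $[1/\Lambda,\Lambda]\times[-\Lambda,\Lambda]^d$, where $\Lambda>\max\alpha_j/\min\alpha_j$ is an integer. Let $I=[N/\Lambda,\Lambda N]\cap\Z$ and $r=2\Lambda N^{-1/d}$. For $y\in(\T^d)^I$ define
$$F(y)=\int\prod_{n\in I}\exp\Big(-f\big(n/N,\,N^{1/d}(y_n-z)\big)\Big)\,d\rho_N(z).$$
The Laplace functional of $\Pi_N$ is $F(Y)$, where $Y$ is the orbit of $x$. The integral of $F$ against Lebesgue measure is
$$\overline F=\prod_{n\in I}\Big(1-\frac1N\int_{\R^d}\big(1-e^{-f(n/N,y)}\big)\,dy\Big)\to\exp\Big(-\iint(1-e^{-f})\Big),$$
and the limit is the Laplace functional of the Poisson process. So we must show that $F(Y)-\overline F\to0$ almost surely.

The $n$-th factor in $F$ equals $1$ unless $z$ is in the cube of side $r$ centered at $y_n$. This gives two properties.
\begin{enumerate}
\item[(F1)] Changing one point $y_n$ changes $F$ by $O(1/N)$, and $F$ is $O(1)$-Lipschitz in each $y_n$.
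\item[(F2)] Let $n\neq n'$, and give each of $y_n,y_{n'}$ two values. The mixed second difference of $F$ is $O(1/N)$. It vanishes unless one of the values of $y_n$ is within $r$ of one of the values of $y_{n'}$ in every coordinate.
\end{enumerate}

\textbf{Ordering the variables} Call a pair $(j,n)$, with $1\leq j\leq d$ and $n\in I$, a \emph{slot}, and call $\alpha_jn$ its \emph{position}. Number the slots $i=1,\dots,d|I|$ by increasing position, breaking ties arbitrarily. For the slot $i=(j,n)$ put $Y_i=m_j^nx_j\bmod1$. Every unit interval contains $O(1)$ positions, and by the choice of $\Lambda$ consecutive positions differ by $O(1)$.

Let $C$ be a constant for which Proposition \ref{Prop predict} holds with $K=2$ in every coordinate. The variable $Y_l$ is determined to within $N^{-3}$ by the digits up to its position plus $O(\log N)$. So there is an integer $G=O(\log N)$ such that, if $i=(j,n)$ and $l\leq i-G$, then $Y_l$ is within $N^{-3}$ of an $\cF_{\lfloor\alpha_jn-C\log(\Lambda N)\rfloor}$ measurable variable.

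For a set $S$ of slots, let $F_S$ be obtained from $F$ by substituting $Y_i$ for $i\in S$ and integrating out the other slots. For $l<i$ put
$$D_{l,i}=F_{[1,l]\cup\{i\}}-F_{[1,l]},$$
where $[1,l]$ is empty if $l\leq0$. Then $D_{l,i}=O(1/N)$, and
\begin{equation}\label{Eq telescope}
F(Y)-\overline F=\sum_iD_{i-1,i}=\sum_iD_{i-G,i}+\sum_i\big(D_{i-1,i}-D_{i-G,i}\big).
\end{equation}

\textbf{The first sum} We have $D_{i-G,i}=g_i(Y_i)$, where the function $g_i$ depends only on $Y_1,\dots,Y_{i-G}$ and has mean zero. By (F1), $g_i$ is $O(1/N)$ and $O(1)$-Lipschitz. Replacing $Y_1,\dots,Y_{i-G}$ by their approximations preserves these properties, and changes $g_i$ by $O(N^{-2})$. After this replacement, a fixed constant multiple of $Ng_i$ satisfies the hypotheses of Proposition \ref{Prop predict}, with $\Lambda N$ in place of $N$. Applying it in each coordinate, $\sum_iD_{i-G,i}\to0$ almost surely.

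\medskip
\textbf{The second sum} Call the slot $(j,n)$ \emph{crowded} if $\|(m_j^n-m_j^{n-b})x_j\|\leq r$ for some $1\leq b\leq G$. We claim that if $i$ is not crowded and $\max(0,i-G)<l<i$, then
\begin{equation}\label{Eq second difference}
D_{l,i}-D_{l-1,i}=O(r/N).
\end{equation}
Let $U_t$, $t\geq l$, be independent uniform variables on $\T$. The left side is the mean, over these variables, of a mixed second difference of $F$. In it, slot $l$ takes the values $Y_l,U_l$, slot $i$ takes the values $Y_i,U_i$, each slot $t<l$ holds $Y_t$, and each remaining slot holds $U_t$. There are two cases.

Suppose $l$ and $i$ belong to the same coordinate. Then their times are distinct and differ by at most $G$, so $\|Y_l-Y_i\|>r$. Each of the other three pairs of values is within $r$ with probability $O(r)$. So \eqref{Eq second difference} follows from (F2).

Otherwise the two slots are, in some order, $(j,n)$ and $(j',n')$ with $\alpha_j>\alpha_{j'}$. Their positions differ by $O(\log N)$, whereas $\alpha_jn'-\alpha_{j'}n'\geq(\alpha_j-\alpha_{j'})N/\Lambda$. So for large $N$ the slot $(j,n')$ comes after both, and in particular $n\neq n'$. That slot holds a uniform variable, independent of both values of the slot $(j,n)$. Again \eqref{Eq second difference} follows from (F2).

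Summing \eqref{Eq second difference} over $l$, the second sum in \eqref{Eq telescope} is
$$O(Gr)+O\big(\#\{\text{crowded slots}\}/N\big).$$
Since $Gr\to0$, it remains to count the crowded slots. Let $\chi:\T\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ where $\|y\|\leq r$ and to $0$ where $\|y\|\geq2r$. For each $j$ put
$$g(y)=\min\Big(1,\ \sum_{b=1}^G\chi\big((m_j^G-m_j^{G-b})y\big)\Big).$$
This function is not random, its Lipschitz constant is $N^{O(1)}$, and $\int g\,d\lambda\leq4Gr\to0$. If $(j,n)$ is crowded then $g(m_j^{n-G}x_j)=1$. So Proposition \ref{Prop predict}, with a larger $K$, shows that almost surely there are $o(N)$ crowded slots. This completes the proof. \qed

\subsection{Proof of Corollary \ref{Corollary circle}}
By Theorem \ref{Theorem Poisson}, the number of points of $\Pi_N$ in a bounded rectangle converges in distribution to a Poisson variable whose mean is the area.

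For part (1), let $\rho_N$ be uniform on $N^{-1}\Z/\Z$ and take $N=m^k$. Then $z$ corresponds to a uniformly chosen word $w$ of length $k$, and $\Pi_N([0,t]\times[0,1))$ counts the $1\leq n\leq tm^k$ such that $w$ begins at position $n+1$. This equals $c_{tm^k}(w)$ for all but two words.

For part (2), let $\rho_N=\lambda$ and denote the gaps by $\ell_1,\dots,\ell_N$. The probability that $\Pi_N$ has no point in $[0,1]\times[0,t]$ is $\frac1N\sum_i(N\ell_i-t)_+$. These convex functions of $t$ converge to $e^{-t}$, so their right derivatives converge to $-e^{-t}$ for $t>0$. This is the assertion.

For part (3), fix an integer $t\geq1$. Let $k'$ be maximal with $tm^{k'}\leq N$, and let $t'=\lfloor N/m^{k'}\rfloor\in[t,mt)$. For a uniform word $w$ of length $k'$, the variable $Z=c_{t'm^{k'}}(w)/t'$ has mean $1$, so $\EE|Z-1|=2\,\EE(1-Z)_+$. By part (1), applied to the finitely many possible $t'$, this is at most $t^{-1/2}+o(1)$. The positions between $t'm^{k'}$ and $N$ form a proportion at most $1/t$ of all positions. Hence
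$$\sum_{|w|=k'}\big|c_N(w)/N-m^{-k'}\big|\leq t^{-1/2}+2/t+o(1).$$
For large $N$ we have $k(N)\leq k'$, and passing to prefixes does not increase this sum. Letting $t\to\infty$ completes the proof. \qed

\end{document}
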